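\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fH}{\mathfrak H}
\newcommand{\Mb}{\overline M}
\newcommand{\sS}{\mathsf S}
\newcommand{\sI}{\mathsf I}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}
\title{Chow motives and the standard conjectures in genus two}
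\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n$, we decompose the Chow motive of the moduli space of stable
$n$-pointed complex curves of genus two into Tate twists of self dual motives
attached to elliptic and Siegel modular forms. We deduce that these spaces, and
their products, have Chow--K\"unneth decompositions and satisfy Grothendieck's
standard conjectures.
\end{abstract}

Murre \cite{murre} conjectured that the K\"unneth components of the diagonal of
a smooth projective variety lift to orthogonal idempotents modulo rational
equivalence. Grothendieck's Lefschetz standard conjecture asserts that the
inverse of the hard Lefschetz isomorphism is algebraic. We prove both
statements for the moduli space $\Mb_{2,n}$ of stable pointed curves of genus
two, for all $n$. Theorem \ref{thm:main} shows that the Chow motive of
$\Mb_{2,n}$ is a direct sum of Tate twists of
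$$\one,\quad \sS_k,\quad \sS_k\otimes \sS_l,\quad \Sym^2\sS_k,\quad
\wedge^2\sS_k,\quad \sI_{a,b}.$$
Here $\sS_k$ is a motive for the elliptic cusp forms of weight $k$, and
$\sI_{a,b}$ is a motive for the middle intersection cohomology of a local system
on the Satake compactification $A_2^*$. Each of these is self dual and has
cohomology in one degree. Writing $d=n+3$, we obtain a decomposition
$$h(\Mb_{2,n})=\bigoplus_k h^k,\qquad h^{2d-k}\cong h^k(k-d)$$
of Chow motives. As a corollary, the standard conjectures hold for any product
of moduli spaces of stable curves of genus at most two.

When $n\le 9$, the cohomology of $\Mb_{2,n}$ is tautological \cite{cl}, and the
standard conjectures are immediate. Odd cohomology appears at $n=10$, and Siegel
modular forms contribute holomorphic forms from $n=14$ on. The even cohomology
is tautological for $n<20$ by Petersen \cite{petersen2}, but Kiem \cite{kiem}
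shows that it is not of Tate type for $n\ge 21$. The cycles that we need lie on
$\Mb_{2,n}\times\Mb_{2,n}$, and they are not supplied by the cases of the Hodge
conjecture surveyed by Payne \cite{payne}. Predictions about the Chow groups of
$\Mb_{2,n}$, based on Beilinson's conjectures, can be found in \cite{ckp}.
Chow--K\"unneth decompositions are known for Hilbert modular families
\cite{ghm}, and Wildeshaus \cite{wild2} constructed Chow motives for the interior
cohomology of Siegel threefolds in regular weights. For $\Mb_{2,n}$ the
nonregular weights cannot be avoided, and their intersection cohomology need
not be concentrated in one degree.

The proof uses the Torelli map $\Mb_{2,n}\to A_2^*$. In the first section, we
lift the graded pieces of the perverse Leray filtration to Chow motives, under a
hypothesis on the fibres. Corti and Hanamura \cite{ch} obtained such a lift
in general by assuming conjectures of Grothendieck and Murre, and Wildeshaus
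\cite{wild1} developed an unconditional theory for motives of abelian type. Our
argument is a variant of theirs. We then show that a piece splits further
according to degree, provided that its cohomology below the middle is algebraic.
For the pieces with full support, the only group at issue is
$H^2(\cA_2,\V_{a,a})$. In the second section, we check that it is spanned by
Humbert surfaces, by intersecting them with two fixed surfaces and identifying
the results with Hecke operators. In the last section, we treat the pieces
supported on the boundary and assemble the results.

\section{Chow motives and the perverse Leray filtration}

We work over $\C$, and all Chow groups and cohomology groups have rational
coefficients. A {\em quotient variety} is the quotient of a smooth
quasiprojective variety, not necessarily connected, by a finite group.
Intersection theory and Poincar\'e duality extend to these by taking invariants.
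The coarse spaces $\Mb_{g,n}$ are projective quotient varieties \cite{bp}.

We recall the formalism of \cite[\S 2]{ch}. Let $\pi:X\to Y$ and $X'\to Y$ be
projective maps from quotient varieties to a quasiprojective variety. A
correspondence of degree $r$ over $Y$ is an element of
$CH_{\dim X'-r}(X\times_Y X')$, where dimensions are taken componentwise. These
can be composed. A Chow motive over $Y$ is a triple $M=(X,e,r)$, with $e$ an
idempotent of degree $0$ and $r$ a Tate twist. We write $h(X/Y)=(X,1,0)$. There
is a realization functor
$$K(M)=e\,\R\pi_*\Q(r)[2r],$$
which takes the dual $M^\vee=(X,e^t,\dim X-r)$ to the Verdier dual. Motives can
be restricted to open sets and pushed forward along projective maps, and they
have exterior products. When $Y$ is projective, the direct image of $M$ to a point
is an ordinary Chow motive $h(M)$ with cohomology $H^*(Y,K(M))$. A class in
$H^{2p}(Y,K(M))$ is {\em algebraic} if it comes from a morphism
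$\one(-p)\to h(M)$.

The functor $K$ is built from the six operations and cycle classes, so it lifts
to Saito's mixed Hodge modules \cite{saito1,saito2}. By the decomposition
theorem, $K(M)$ is a finite sum of complexes
$$P(Z,\cV)=IC_Z(\cV)[-j].$$
Here $Z\subseteq Y$ is closed and irreducible, $\cV$ is an irreducible
polarizable variation of Hodge structure of weight $j$ on an open subset of $Z$,
and $IC_Z(\cV)$ is normalized to be generically $\cV$ in degree $0$. We call
$w=j+\dim Z$ the {\em centre} of $P(Z,\cV)$. A polarization gives
\begin{equation}\label{eq:dual}
P(Z,\cV)^\vee\cong P(Z,\cV(w)).
\end{equation}
Let
$$\rho(M)=\bigoplus_k {}^p\cH^k(K(M)),\qquad \rho(X)=\rho(h(X/Y)).$$
Then $\rho$ is a functor to the semisimple category of graded polarizable Hodge
modules, and we regard the $P(Z,\cV)$ as simple objects of this category.
Objects and morphisms there decompose canonically by strict support. We
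indicate the component with support $Z$ by a subscript.

From now on, $Y$ is projective. Let us say that $\pi:X\to Y$ has {\em good
fibres} if, for every irreducible closed $Z\subseteq Y$, there exist a smooth
dense open set $Z^\circ\subseteq Z$, a smooth projective map $t:T\to Z^\circ$
and a surjective $Z^\circ$-morphism $g:T\to\pi^{-1}Z^\circ$ such that for all
$y\in Z^\circ$:
\begin{enumerate}
\item[(G1)] the motive of $T_y$ is finite dimensional in Kimura's sense;
\item[(G2)] the Hodge conjecture holds for $T_y\times T_y$, and hence for $T_y$.
\end{enumerate}
We use (G1) only through the fact that homologically trivial correspondences of
degree $0$ on $T_y$ are nilpotent \cite[prop 7.5]{kimura}. Let
$\langle X\rangle$ be the category of direct summands of finite sums of twists
of $h(X/Y)$.

\begin{thm}\label{thm:lift}
Suppose that $\pi$ has good fibres.
\begin{enumerate}
\item Every object of $\langle X\rangle$ is a finite sum of objects $M$ for which
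$\rho(M)$ is simple. We call such objects simple.
\item Objects $M,M'$ of $\langle X\rangle$ are isomorphic if and only if
$\rho(M)\cong\rho(M')$.
\item If $M$ is simple with centre $w$, then $M^\vee\cong M(w)$.
\end{enumerate}
\end{thm}

Three lemmas are needed. In them, $Z^\circ$ may be shrunk at will, and
$i:Z^\circ\to Y^\circ$ is its inclusion as a closed subset of an open set
$Y^\circ\subseteq Y$. We omit twists and shifts which are forced by degrees. A
disjoint union of copies of $X$ again has good fibres, so it is enough to
consider correspondences from $X$ to itself. We also use two standard facts
about a smooth projective family over $Z^\circ$, both of which come from the
countability of the components of the Hilbert scheme (cf.
\cite[\S 3.1]{voisin}).
\begin{enumerate}
\item[(S1)] A flat family of cohomology classes which is algebraic on every fibre
is obtained by restricting a cycle on the total space.
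\item[(S2)] Given a cycle on the total space, either it is rationally trivial
over a dense open subset of $Z^\circ$, or the fibres on which it is rationally
trivial lie over a countable union of proper subvarieties.
\end{enumerate}

\begin{lemma}\label{lemma:weights}
The image of $g_*$ in $\cH^k(i^!\R\pi_*\Q)$ is $W_k$. Over $Y^\circ$, the map
$\rho(g^*)$ is injective on $\rho(X)_Z$, and the image of $\rho(g_*)$ is
$\rho(X)_Z$.
\end{lemma}

\begin{proof}
By \cite[prop 8.2.5]{deligne} applied to the fibres, the kernel of
$$g^*:\cH^k(i^*\R\pi_*\Q)\to R^kt_*\Q$$
is $W_{k-1}$. The first statement is the Verdier dual of this. Now choose a
decomposition of $\R\pi_*\Q$, and let $P$ be the sum of the terms with support
$Z$. Over $Y^\circ$, this is a sum of shifted local systems on $Z^\circ$, and
$\cH^k(P)$ is pure of weight $k$. Therefore $P\to\R t_*\Q$ is injective, and
$\R t_*\Q\to P$ is surjective, on cohomology sheaves. For these two complexes,
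ordinary and perverse cohomology agree up to a shift.
\end{proof}

\begin{lemma}\label{lemma:nil}
An endomorphism $f$ in $\langle X\rangle$ with $\rho(f)=0$ is nilpotent.
\end{lemma}

\begin{proof}
The perverse filtration is finite, so after replacing $f$ by a power we can
assume that $K(f)=0$. Suppose that $f$ is supported over a nonempty closed set
$B\subseteq Y$. By noetherian induction, it suffices to show that a power of $f$
is supported over a smaller closed set.

Let $Z$ be a component of $B$, and choose $Y^\circ=Y-(B-Z^\circ)$ with $Z^\circ$
open in $B$. Since $g\times g$ is proper and surjective, it is surjective on
rational Chow groups. So over $Y^\circ$ we can write $f=g_*ug^*$, where $u$ is a
cycle on $T\times_{Z^\circ}T$. Set $v=ug^*g_*$, which is a correspondence of
degree $0$ on $T$. We have
$$v^2=ug^*fg_*,\qquad f^{N+1}=g_*v^Nug^*.$$
The first identity shows that $v^2$ is homologically trivial on every fibre. By
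(G1), $v$ is nilpotent on every fibre. By (S2) and the uncountability of $\C$,
some power $v^N$ vanishes after shrinking $Z^\circ$. Then $f^{N+1}$ vanishes over
$Y^\circ$, so it is supported over $B-Z^\circ$.
\end{proof}

\begin{lemma}\label{lemma:full}
The functor $\rho$ is full on $\langle X\rangle$.
\end{lemma}

\begin{proof}
Let $\alpha:\rho(X)\to\rho(X)$ be a nonzero morphism, and choose $Z$ of maximal
dimension with $\alpha_Z\ne 0$. By lemma \ref{lemma:weights} and semisimplicity,
we have
$$\alpha_Z=\rho(g_*)\,\beta\,\rho(g^*)$$
over $Y^\circ$, where $\beta$ is a collection of morphisms between twists of the
variations $R^kt_*\Q$. We can view $\beta$ as a flat family of Hodge classes on
the fibres of $T\times_{Z^\circ}T$. By (G2) and (S1), it is induced by a cycle
$u$. Let $f$ be the closure of $g_*ug^*$ in $X\times_YX$. Then
$\rho(f)_Z=\alpha_Z$. As $f$ is supported over $Z$, the other components of
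$\rho(f)$ are supported on proper subvarieties of $Z$. Replace $\alpha$ by
$\alpha-\rho(f)$ and repeat. The process ends after finitely many steps.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:lift}]
By the last two lemmas, $\End(M)\to\End(\rho(M))$ is surjective with nil kernel.
Therefore a decomposition of the identity into orthogonal idempotents can be
lifted, and this proves (1). Lifts of mutually inverse isomorphisms between
$\rho(M)$ and $\rho(M')$ compose to unipotent endomorphisms, so they are
isomorphisms. This proves (2), and (3) follows from (2) and \eqref{eq:dual}.
\end{proof}

The next two lemmas will be used to identify simple summands and to construct
cycles on them. We continue to assume that $\pi$ has good fibres.

\begin{lemma}\label{lemma:boundary}
Let $D\to X$ be a $Y$-morphism from a projective quotient variety with good
fibres over $Y$. Suppose that its image contains $\pi^{-1}B$, where
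$B\subseteq Y$ is closed. Then every simple summand of $\rho(X)$ supported in $B$
occurs in $\rho(D)$.
\end{lemma}

\begin{proof}
For $Z\subseteq B$, a family $T$ chosen for $D$ will also serve for $X$. The
injection $\rho(X)_Z\to\rho(T)$ of lemma \ref{lemma:weights} then factors through
$\rho(D)_Z$.
\end{proof}

\begin{lemma}\label{lemma:cycles}
Let $M$ be a twist of a summand of $h(X/Y)$. Suppose that
$i^!K(M)\cong\cW[-2p]$, where $\cW$ is a pure variation of weight $2p$ on
$Z^\circ$. Let
$$\xi\in H^0(Z^\circ,\cW)=H^{2p}_{Z^\circ}(Y^\circ,K(M))$$
have type $(p,p)$. Then, after shrinking $Z^\circ$, the image of $\xi$ in
$H^{2p}(Y^\circ,K(M))$ is the restriction of an algebraic class.
\end{lemma}

\begin{proof}
We can assume that $M=(X,e,0)$. Then $\cW$ is a summand of
$\cH^{2p}(i^!\R\pi_*\Q)$ lying in $W_{2p}$, so $eg_*$ maps onto it by lemma
\ref{lemma:weights}. By semisimplicity, $\xi$ lifts to a flat family of Hodge
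classes on the fibres of $T$. By (G2) and (S1), this comes from a cycle $\gamma$
on $T$. The cycle $eg_*\gamma$ is supported over $Z^\circ$, and its class with
supports is $\xi$. Take its closure in $X$ and apply $e$.
\end{proof}

A Tate motive will mean a finite sum of motives $\one(p)$. Call a simple object
$M$ with centre $w$ {\em balanced} if there is a decomposition
$h(M)=\bigoplus_kN^k$ such that $N^k$ has no cohomology outside degree $k$, and
$$N^{2w-k}\cong N^k(k-w).$$
This property is stable under twists. It holds when the cohomology of $h(M)$ lies
in degree $w$. It also holds when $h(M)$ is a Tate motive, by theorem
\ref{thm:lift}(3).

\begin{thm}\label{thm:criterion}
Suppose that $\pi$ has good fibres.
\begin{enumerate}
\item Let $M$ be simple, with $\rho(M)=P(Z,\cV)$ of centre $w$. Suppose that
$IH^m(Z,\cV)$ is spanned by algebraic classes for all $m<\dim Z$. Then
$h(M)=\sT\oplus N$, where $\sT$ is a Tate motive, $N$ has cohomology
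$IH^{\dim Z}(Z,\cV)$ in degree $w$ and no other, and $N^\vee\cong N(w)$.
Moreover, $M$ is balanced.
\item If $X$ has pure dimension $d$, and all simple summands of $h(X/Y)$ are
balanced, then $h(X)$ has a Chow--K\"unneth decomposition $\bigoplus h^k$ with
$h^{2d-k}\cong h^k(k-d)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Intersection with an ample class pulled back from $Y$ preserves algebraic
classes. So by the hard Lefschetz theorem for intersection cohomology,
$IH^m(Z,\cV)$ is also spanned by algebraic classes for $m>\dim Z$. (The same
reflection is used in the proof of \cite[thm 1.2]{arapura}.) Choosing bases, we
get a Tate motive $\sT$ and a morphism $\alpha:\sT\to h(M)$ which identifies
$H^*(\sT)$ with the cohomology of $h(M)$ outside degree $w$.

Theorem \ref{thm:lift}(3) gives an isomorphism $\phi:h(M)\to h(M)^\vee(-w)$. It
pairs degree $k$ perfectly with degree $2w-k$. Therefore
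$$\alpha^\vee\phi\alpha:\sT\to\sT^\vee(-w)$$
is an isomorphism on cohomology. Since these are Tate motives, it is an
isomorphism. Thus $\alpha$ splits, and $h(M)=\sT\oplus N$. Write $\phi$ as a
block matrix for this decomposition. Both $\phi$ and $\phi_{11}$ are invertible,
so $\phi_{22}-\phi_{21}\phi_{11}^{-1}\phi_{12}$ is an isomorphism
$N\to N^\vee(-w)$. The isomorphism $\phi_{11}$ shows that $M$ is balanced.

(2) Choose decompositions $h(M)=\bigoplus N^k$ for the simple summands,
compatibly with twists. Let $h^k$ be the sum of all the terms $N^k$. This is a
Chow--K\"unneth decomposition. Since $h(X/Y)^\vee(-d)=h(X/Y)$, the operation
$$M\mapsto M^\vee(-d)\cong M(w-d)$$
permutes the isomorphism classes of simple summands and preserves their
multiplicities. The part of $h(M(w-d))$ in degree $2d-k$ is
$N^{2w-k}(w-d)\cong N^k(k-d)$. Now sum over $M$.
\end{proof}

\section{Humbert surfaces with coefficients}

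Let $\cA_2=[Sp_4(\Z)\backslash\fH_2]$ be the moduli stack of principally
polarized abelian surfaces. For $a\ge b\ge 0$, let $\V_{a,b}$ be the variation
of weight $a+b$ attached to the irreducible representation of $Sp_4$ with highest
weight $(a,b)$. Let $S_k$ be the space of cusp forms of weight $k$ for
$SL_2(\Z)$, and let $s_k$ be its dimension. The following is Poincar\'e dual to
part of \cite[thm 2.1]{petersen1}.

\begin{thm}[Petersen]\label{thm:petersen}
Let $(a,b)\ne(0,0)$. Then $H^m(\cA_2,\V_{a,b})=0$ for $m\le 1$. The space
$H^2(\cA_2,\V_{a,b})$ has dimension $s_{2a+4}$ if $a=b$ is even, and it is zero
otherwise.
\end{thm}

Since $s_8=0$, we only need to study $\V_{a,a}$ for even $a\ge 4$. Fix such an $a$
for the rest of this section. We recall the classical description of Humbert
surfaces (cf. \cite[chap IX]{vdg}). Let $U=\Q\oplus M_2(\Q)$, with the lattice
$\Lambda=\Z\oplus M_2(\Z)$ and the quadratic form
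$$Q(x)=r^2+4\det A,\qquad x=(r,A),\quad
A=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}.$$
The group $Sp_4$ acts on $U$ through the isogeny $Sp_4\to SO(Q)$, and $Sp_4(\Z)$
preserves $\Lambda$. The associated variation is $\V_{1,1}(1)$. A vector $x$ with
$Q(x)>0$ is a Hodge class precisely along the divisor
\begin{equation}\label{eq:humbert}
\DD_x=\left\{\begin{pmatrix}\tau_1&z\\ z&\tau_2\end{pmatrix}\in\fH_2\ \middle|\
\alpha\tau_1+\beta-\gamma(\tau_1\tau_2-z^2)-\delta\tau_2+rz=0\right\}.
\end{equation}
The representation underlying $\V_{a,a}(a)$ is the dual of the space of harmonic
polynomials of degree $a$ on $U$. Evaluation at $x$ gives a vector $ev_x$ in it.
This is the image of $x^{\otimes a}$, so it is a Hodge class along $\DD_x$. For
each integer $D>0$, the locally finite sum
$$Z_D=\sum_{x\in\Lambda,\ Q(x)=D}\DD_x\otimes ev_x$$
is invariant under $Sp_4(\Z)$. The exponential sequence, tensored with the local
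system, assigns to it a class $[Z_D]\in H^2(\cA_2,\V_{a,a})$. We ignore Tate
twists in this section.

\begin{prop}\label{prop:humbert}
The classes $[Z_D]$ span $H^2(\cA_2,\V_{a,a})$.
\end{prop}

Spanning theorems of this kind are usually proved by theta lifting
\cite{weissauer,blmm}. In level one, there is a direct argument. Define maps
$\iota_1,\iota_2:\fH\times\fH\to\fH_2$ and $B_1,B_2:U\to M_2(\Q)$ by
\begin{align*}
\iota_1(u,v)&=\begin{pmatrix}u&0\\0&v\end{pmatrix}, & B_1(x)&=A,\\
\iota_2(u,v)&=\frac12\begin{pmatrix}u+v&u-v\\u-v&u+v\end{pmatrix}, &
B_2(x)&=\begin{pmatrix}r+\alpha-\delta&2\beta\\ 2\gamma&r-\alpha+\delta
\end{pmatrix}.
\end{align*}
The image of $\iota_1$ parameterizes products of elliptic curves, and that of
$\iota_2$ parameterizes bielliptic surfaces. We have
\begin{equation}\label{eq:det}
Q(x)=r^2+4\det B_1(x)=(\tr A)^2+\det B_2(x).
\end{equation}
Each $\iota_m$ is equivariant for a homomorphism $SL_2\times SL_2\to Sp_4$
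defined over $\Q$, and a pair $(g_1,g_2)$ changes $B_m(x)$ to
$g_2B_m(x)g_1^{-1}$. Fix a torsion free principal congruence subgroup
$\Gamma\subset\Gamma(2)$ such that both homomorphisms take
$\Gamma\times\Gamma$ into $Sp_4(\Z)$.

Substituting into \eqref{eq:humbert}, we find that $\iota_m^*\DD_x$ is defined by
\begin{equation}\label{eq:graph}
b_{11}u+b_{12}=v(b_{21}u+b_{22}),\qquad (b_{pq})=B_m(x).
\end{equation}
If $B_m(x)\ne0$, this is the graph of $B_m(x)$, with multiplicity one, when
$\det B_m(x)>0$, and it is empty otherwise. For a form $f$ of weight $j+2$, put
$$(f|B)(u)=(\det B)^{j+1}(b_{21}u+b_{22})^{-j-2}f(Bu).$$

\begin{lemma}\label{lemma:hecke}
Let $m\in\{1,2\}$, and let $j>0$ be even. Let $c$ be a polynomial on $U$, invariant
under the corresponding action of $SL_2\times SL_2$, such that the entries of
$c(x)\Sym^jB_m(x)$ are harmonic of degree $a$. Define operators on
$S_{j+2}(\Gamma)$ by
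$$\Theta_Df=\sum_x c(x)\,f|B_m(x),$$
where $x$ runs over the vectors of $\Lambda$ with $Q(x)=D$ and $\det B_m(x)>0$,
modulo $1\times\Gamma$. Then every linear relation among the $[Z_D]$ also holds
among the $\Theta_D$.
\end{lemma}

\begin{proof}
By hypothesis, $ev_x\mapsto c(x)\Sym^jB_m(x)$ defines an
$SL_2\times SL_2$-equivariant map from the representation underlying $\V_{a,a}$
to $\End(\Sym^j\Q^2)$. Apply it to the coefficients of $Z_D$. The terms with
$B_m(x)=0$ disappear, because $j>0$. The remaining divisors do not contain the
image of $\iota_m$. By \eqref{eq:graph}, the pullback of the resulting class to
$(\Gamma\backslash\fH)^2$ is represented by
$$\sum_{Q(x)=D,\ \det B_m(x)>0}c(x)\,\mathrm{graph}(B_m(x))\otimes\Sym^jB_m(x).$$
This class defines a map
$$H^1_c(\Gamma\backslash\fH,\Sym^j)\to H^1(\Gamma\backslash\fH,\Sym^j).$$
Up to a fixed sign, it is the natural map followed by the action of the displayed
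correspondence. The Eichler--Shimura map
$f\mapsto f(v)\binom{v}{1}^{j}dv$ embeds $S_{j+2}(\Gamma)$ into the image of the
natural map. Pulling this form back by $B$, and applying $\Sym^j$ of the adjugate
of $B$, gives the form attached to $f|B$. So the correspondence acts on cusp
forms by $\Theta_D$.
\end{proof}

The entries of $\Sym^jB$ are harmonic for the form $\det B$, since they are
combinations of $j$th powers of isotropic linear forms. By \eqref{eq:det}, the
lemma therefore applies with $j=a$ and $c=1$, for either value of $m$. The
Laplacian of $Q$ is
$\partial_r^2+\partial_\alpha\partial_\delta-\partial_\beta\partial_\gamma$. If
$p(A)$ is harmonic of degree $a-2$, the Laplacian takes $r^2p$ to $2p$ and
$(\det A)p$ to $ap$. So the lemma also applies with
\begin{equation}\label{eq:second}
m=1,\qquad j=a-2,\qquad c=ar^2-2\det A.
\end{equation}

The next lemma can also be extracted from \cite{petersen2}, where Eisenstein
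cohomology is used. Our proof rests on the intersection of the product and
bielliptic loci, which was exploited by Graber and Pandharipande \cite{gp}.

\begin{lemma}\label{lemma:Z1}
The class $[Z_1]$ is nonzero.
\end{lemma}

\begin{proof}
Take $m=2$, $j=a$ and $c=1$. If $x\in\Lambda$ has $Q(x)=1$ and $\det B_2(x)>0$,
then $\tr A=0$ by \eqref{eq:det}. In this case $r$ is odd, and
$B_2(x)=rI+2A$ lies in $\Gamma(2)$. Each element of $\Gamma(2)$ arises exactly
once in this way, because its diagonal entries are congruent modulo $4$. Thus
$\Theta_1$ acts on $S_{a+2}(\Gamma(2))$ as multiplication by
$[\Gamma(2):\Gamma]$. This space has dimension $a/2-1>0$. So $\Theta_1\ne0$, and
lemma \ref{lemma:hecke} applies.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:humbert}]
Let $f_1=\sum a_1(\nu)q^\nu\in S_{a+2}$ and $f_2=\sum a_2(\nu)q^\nu\in S_a$. On
a form of level one, summing $f|A$ over the integral matrices of determinant $\nu$
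modulo $\Gamma$ gives $[SL_2(\Z):\Gamma]\,T_\nu f$. The first Fourier coefficient
of $T_\nu f$ is the $\nu$th coefficient of $f$. Apply lemma \ref{lemma:hecke} to
$f_1$ with $m=1$, $j=a$, $c=1$, and to $f_2$ with the data \eqref{eq:second}. We
obtain a linear functional $\ell$ on the complex span of the $[Z_D]$ such that
$$\ell[Z_D]=\sum_{r^2+4\nu=D,\ \nu>0}\bigl(a_1(\nu)+(ar^2-2\nu)a_2(\nu)\bigr).$$
It depends linearly on $(f_1,f_2)$, and $\ell[Z_1]=0$.

We claim that $\ell=0$ implies $f_1=f_2=0$. Let $F_m=\sum a_m(\nu)q^{4\nu}$, let
$\theta=\sum_{r\in\Z}q^{r^2}$, and write a dot for $q\,d/dq$. Then
$$\sum_D\ell[Z_D]\,q^D=(F_1-\tfrac12\dot F_2)\,\theta+aF_2\,\dot\theta.$$
Write $\theta=\theta_0+\theta_1$ according to the parity of $r$. If $\ell=0$, we
can separate the exponents modulo $4$ to get
$$(F_1-\tfrac12\dot F_2)\,\theta_\epsilon+aF_2\,\dot\theta_\epsilon=0,
\qquad\epsilon=0,1.$$
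The determinant $\theta_0\dot\theta_1-\theta_1\dot\theta_0=2q+\cdots$ is nonzero.
Hence $F_2=0$ and then $F_1=0$, as claimed.

We have found $s_{a+2}+s_a$ independent functionals, all of which vanish on the
nonzero class $[Z_1]$. So the span of the $[Z_D]$ has dimension at least
$s_{a+2}+s_a+1$. Finally,
$$s_{a+2}+s_a+1=s_{2a+4}.$$
Indeed, for $a=4,6,8,10,12,14$ both sides equal $1,1,1,2,2,2$, and both increase
by $2$ when $a$ increases by $12$. The proposition now follows from theorem
\ref{thm:petersen}.
\end{proof}

\section{Moduli of pointed curves of genus two}

We use script letters for stacks and roman letters for coarse spaces. Let
$Y=A_2^*$ be the Satake compactification. By Igusa \cite{igusa}, it is the
weighted projective space $\PP(4,6,10,12)$. The Torelli map extends to a morphism
$$\pi:\Mb_{2,n}\to Y$$
which takes a stable curve to the Jacobian of its normalization \cite{namikawa}.
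Identify $\Mb_{1,1}$ with $\PP^1$. For even $a\ge0$, let $\V_a$ be the $a$th
symmetric power of the first cohomology of the universal elliptic curve. It
descends to an open subset of $\PP^1$. Likewise, $\V_{a,b}$ descends to an open
subset of $Y$ when $a+b$ is even.

\begin{thm}\label{thm:main}
There exist Chow motives $\sS_k$, for even $k\ge4$, and $\sI_{a,b}$, for
$a\ge b\ge0$ with $a+b$ even and positive, whose only cohomology groups are
$$H^{k-1}(\sS_k)=IH^1(\PP^1,\V_{k-2}),\qquad
H^{a+b+3}(\sI_{a,b})=IH^3(Y,\V_{a,b}),$$
and which have the following properties.
\begin{enumerate}
\item For every $n\ge0$, the Chow motive of $\Mb_{2,n}$ is a finite direct sum of
Tate twists of motives of the form
\begin{equation}\label{eq:list}
\one,\quad \sS_k,\quad \sS_k\otimes\sS_l\ (k\ne l),\quad \Sym^2\sS_k,\quad
\wedge^2\sS_k,\quad \sI_{a,b}.
\end{equation}
\item Each motive $N$ in \eqref{eq:list} has cohomology in a single degree $w$,
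and $N^\vee\cong N(w)$.
\item With $d=n+3$, there is a Chow--K\"unneth decomposition
$h(\Mb_{2,n})=\bigoplus h^k$ such that $h^{2d-k}\cong h^k(k-d)$.
\end{enumerate}
\end{thm}

We prepare for the proof by checking that the relevant maps have good fibres. We
use the following facts.

Abelian varieties have finite dimensional motives \cite{kimura}, and the Hodge
classes on any power of an abelian variety of dimension at most two are generated
by divisors \cite[thm 0.1]{mz}. Therefore (G1) and (G2) hold for any smooth
projective variety whose motive is a summand of a sum of twists of motives of
powers of one such abelian variety.

The Fulton--MacPherson space $C[m]$ of a smooth projective curve $C$ is obtained
from $C^m$ by explicit blow ups, which can be performed in families \cite{fm}. Its
motive is a sum of twists of motives of powers of $C$ \cite{li}, and the
corresponding statement holds for the variations of Hodge structure in a family.
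The fibre of $\overline{\cM}_{2,n}\to\overline{\cM}_2$ over a smooth curve $C$
is $C[n]$. The fibre $F_m(E)$ of $\overline{\cM}_{1,m}\to\overline{\cM}_{1,1}$
over an elliptic curve $E$ satisfies $E\times F_m(E)\cong E[m]$. Both maps are
smooth and projective over the locus of smooth curves. Their higher direct images
are thus sums of twists of the $\V_{a,b}$, respectively of the symmetric powers of
$H^1(E)$. On passing to the coarse space, the summands of odd weight disappear,
because the generic automorphism acts on them by $-1$. The other summands become
intersection complexes with full support, since the stacks are finite quotients
of smooth varieties.

\begin{lemma}\label{lemma:genus1}
The map $\Mb_{1,m}\to\PP^1$ has good fibres. The motive $h(\Mb_{1,m}/\PP^1)$ is
a sum of twists of simple motives $E_\alpha$, with
$\alpha\in\{\infty,0,2,4,\ldots\}$. Here $E_\infty=h(\{\infty\}/\PP^1)$,
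$E_0=h(\PP^1/\PP^1)$, and $\rho(E_a)=P(\PP^1,\V_a)$ for even $a$. All of these
are balanced.
\end{lemma}

\begin{proof}
If $Z\ne\{\infty\}$, then a finite \'etale cover of a suitable $Z^\circ$ carries
a family of elliptic curves with the given moduli, and we take for $T$ the
associated family of spaces $F_m(E)$. The fibre over $\infty$ is covered by
$\Mb_{0,m+2}$, which has a Tate motive \cite{keel}. So the fibres are good. This
remains true for a disjoint union of several $\Mb_{1,m}$, together with $\PP^1$
and $\{\infty\}$, and we apply theorem \ref{thm:lift} to such a union.

By the preceding discussion, a simple summand which is not supported at $\infty$
is a twist of some $P(\PP^1,\V_a)$. By lemma \ref{lemma:boundary}, a simple
summand at $\infty$ is a twist of $\rho(E_\infty)$. Each $\V_a$ occurs, for
$m=a+1$, and the motive $E_a$ is independent of choices by theorem
\ref{thm:lift}(2). The motives $h(E_\infty)$ and $h(E_0)$ are Tate. For $a>0$,
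the local system $\V_a$ has no invariants or coinvariants, so $h(E_a)$ has
cohomology only in degree $a+1$, which is its centre.
\end{proof}

We set $\sS_{a+2}=h(E_a)$ for even $a>0$. Its cohomology is that of Scholl's
motive \cite{scholl} for cusp forms of weight $a+2$.

Let $q:\PP^1\times\PP^1\to Y$ be the extension of the map
$(E,E')\mapsto E\times E'$. Its fibres are the orbits of the involution $\sigma$
which exchanges the factors, and its image is $B=Y-M_2$. The gluing maps give a
surjection
$$D=\Mb_{1,n+2}\ \sqcup\coprod_{I\subseteq\{1,\ldots,n\}}
\Mb_{1,|I|+1}\times\Mb_{1,n-|I|+1}\longrightarrow\pi^{-1}B.$$
The first component maps to $Y$ through $\PP^1\times\{\infty\}$, and the others
map through $\PP^1\times\PP^1$.

\begin{lemma}\label{lemma:good}
The disjoint union $X=\Mb_{2,n}\sqcup D\sqcup Y$ has good fibres over $Y$.
\end{lemma}

\begin{proof}
If $Z\not\subseteq B$, we can choose $Z^\circ\subseteq M_2$ so that a finite
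\'etale cover of it carries a family of curves with the given moduli. The fibre of
$X$ at the point $[C]$ is covered by copies of $C[n]$ and a point. If
$Z\subseteq B$, the fibre at $q(j,j')$ is covered by a point and by products of
two factors, each of the form $F_m(E)$, $F_m(E')$ or $\Mb_{0,m}$. Here $E$ and
$E'$ have invariants $j$ and $j'$, and a curve is omitted when its invariant is
infinite. These covers also form smooth projective families over a finite \'etale
cover of a suitable $Z^\circ$. Conditions (G1) and (G2) follow by using the
abelian variety $J(C)$ in the first case and $E\times E'$ in the second.
\end{proof}

The same argument applies if we use several values of $n$ at once. So the motives
constructed below do not depend on $n$.

\begin{prop}\label{prop:boundary}
Let $M$ be a simple summand of $h(\Mb_{2,n}/Y)$ supported in $B$. Then $M$ is
balanced, and $h(M)$ is a sum of twists of motives of the first five types in
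\eqref{eq:list}.
\end{prop}

\begin{proof}
By lemma \ref{lemma:boundary} and theorem \ref{thm:lift}, $M$ is a summand of
$h(D/Y)$. By lemma \ref{lemma:genus1}, the latter is a sum of twists of motives
$q_*(E_\alpha\boxtimes E_\beta)$.

If $\alpha\ne\beta$, then this motive is simple. When both indices are finite,
this is because $\V_\alpha\boxtimes\V_\beta$ is irreducible and not isomorphic to
its pullback by $\sigma$. When $\beta=\infty$, it is because $q$ is injective on
$\PP^1\times\{\infty\}$. If $\alpha=\beta$, then $\sigma$ acts on the motive over
$Y$. The two eigenspaces have direct images $\Sym^2h(E_\alpha)$ and
$\wedge^2h(E_\alpha)$. For finite $\alpha$ both are simple, since the generic
local system has length two and $\sigma$ exchanges the two sheets. For
$\alpha=\infty$, one is simple and the other is zero.

Up to twist, there are therefore three possibilities.
\begin{enumerate}
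\item $\alpha,\beta\in\{0,\infty\}$, and $h(M)$ is a Tate motive.
\item $h(M)$ is $\sS_k$, $\sS_k\otimes\sS_l$, $\Sym^2\sS_k$ or $\wedge^2\sS_k$,
and its cohomology lies in the degree given by the centre of $M$.
\item $h(M)=\sS_k\otimes h(\PP^1)=\sS_k\oplus\sS_k(-1)$, and the centre is $k$.
\end{enumerate}
In each case $M$ is balanced.
\end{proof}

\begin{prop}\label{prop:interior}
Let $M$ be a simple object of $\langle X\rangle$ with $\rho(M)=P(Y,\V_{a,b})$,
where $(a,b)\ne(0,0)$. Then $IH^m(Y,\V_{a,b})$ is spanned by algebraic classes for
$m<3$.
\end{prop}

\begin{proof}
Write $IC=IC_Y(\V_{a,b})$. By the support conditions for intersection complexes,
removing a closed set of codimension at least two induces an injection on
$H^m(-,IC)$ for $m\le2$. Since $Y-A_2$ has codimension two, we get
$$IH^m(Y,\V_{a,b})\subseteq H^m(A_2,IC)=H^m(\cA_2,\V_{a,b}),\qquad m\le2.$$
By theorem \ref{thm:petersen}, we can assume that $m=2$ and that $a=b\ge4$ is
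even. By proposition \ref{prop:humbert}, it is enough to show that each Humbert
class $[Z_D]$ is the restriction of an algebraic class.

Let $Z\subset Y$ be the closure of a component of the support of $Z_D$. On a fine
level cover of $A_2$, restriction with supports to a smooth divisor takes
$\V_{a,a}$ to $\V_{a,a}(-1)[-2]$. Taking invariants shows that
$i^!K(M)\cong\cW[-2a-2]$ on a suitable $Z^\circ$, where $\cW$ is pure of weight
$2a+2$. The coefficients of $Z_D$ give a flat section $\xi_Z$ of $\cW$ of type
$(a+1,a+1)$. Remove a closed set of codimension at least two from $Y$, so that the
remaining open set $Y^\circ$ lies in $A_2$ and meets the support of $Z_D$ in the
disjoint union of the sets $Z^\circ$. The restriction of $[Z_D]$ to $Y^\circ$ is
the sum of the images of the $\xi_Z$. By lemma \ref{lemma:cycles}, it agrees with
the restriction of an algebraic class, after a further shrinking in codimension
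two. As $H^2(A_2,IC)\to H^2(Y^\circ,IC)$ is injective, the two classes agree on
$A_2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
By lemma \ref{lemma:good} and theorem \ref{thm:lift}, $h(\Mb_{2,n}/Y)$ is a sum of
simple motives. Those supported in $B$ are described by proposition
\ref{prop:boundary}. For any other summand $M$, restriction to $M_2$ shows that,
up to twist, $\rho(M)=P(Y,\V_{a,b})$ with $a+b$ even. Every such pair $(a,b)$
occurs when $n=a+b$.

If $(a,b)=(0,0)$, then $M\cong h(Y/Y)$ by theorem \ref{thm:lift}(2). So $h(M)$ is
the motive of a weighted projective space, which is Tate. Otherwise, proposition
\ref{prop:interior} and theorem \ref{thm:criterion}(1) show that $M$ is balanced
and that $h(M)$ is the sum of a Tate motive and a self dual motive with cohomology
$IH^3(Y,\V_{a,b})$. We define $\sI_{a,b}$ to be this last summand.

This proves (1), as well as (2) for $\sI_{a,b}$. Theorem \ref{thm:lift}(3) gives
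$\sS_k^\vee\cong\sS_k(k-1)$, and the remaining cases of (2) follow. All simple
summands are balanced, so theorem \ref{thm:criterion}(2) gives (3).
\end{proof}

Self duality of the pieces of a fibration is also the route to the Lefschetz
conjecture taken in \cite{acls} for certain Lagrangian fibrations. In our case it
gives the following.

\begin{cor}\label{cor:standard}
Let $V$ be a finite product of spaces $\Mb_{g_i,n_i}$ with all $g_i\le2$. Then $V$
has a Chow--K\"unneth decomposition, the Lefschetz and K\"unneth standard
conjectures hold for $V$, and homological and numerical equivalence coincide on
$V$.
\end{cor}

\begin{proof}
Each factor has a Chow--K\"unneth decomposition satisfying the symmetry in theorem
\ref{thm:main}(3). In genus one this follows from lemma \ref{lemma:genus1} and
theorem \ref{thm:criterion}(2), and in genus zero the motive is Tate. Taking
tensor products, we get such a decomposition for $V$. In particular, the
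K\"unneth conjecture holds.

Let $d=\dim V$ and $k\le d$, and let $L$ be multiplication by an ample class. The
isomorphism $h^{2d-k}\cong h^k(k-d)$ is an algebraic correspondence $\phi$ which
induces an isomorphism $H^{2d-k}(V)\to H^k(V)$. By hard Lefschetz,
$\phi L^{d-k}$ is an automorphism of $H^k(V)$. By the Cayley--Hamilton theorem,
its inverse is a polynomial in it with rational coefficients. Therefore
$$(L^{d-k})^{-1}=(\phi L^{d-k})^{-1}\phi$$
is algebraic, which is the Lefschetz conjecture. It implies that the primitive
components of an algebraic class are algebraic \cite{kleiman}. The Hodge--Riemann
relations then show that the intersection pairing on algebraic classes is
nondegenerate. This is the last assertion.
\end{proof}

\begin{rmk}
The motive $\sI_{7,7}$ accounts for the Saito--Kurokawa lift of the cusp form of
weight $18$. The Hodge and Tate conjectures predict a correspondence relating it
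to $\sS_{18}$, and hence a cycle on $\Mb_{1,17}\times\Mb_{2,14}$ for which no
construction is known \cite{payne}. We do not construct this cycle. Our argument
compares each piece only with its own dual, which is why corollary
\ref{cor:standard} applies to this product nevertheless.
\end{rmk}

\end{document}
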